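\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{ques}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
Carr proved that two elements of a right-angled Artin group always generate an undistorted subgroup. We show that distortion can exceed every recursive function as soon as either hypothesis is relaxed. Given a finitely generated subgroup $S$ of a cubulated group $K$, we construct a cubulated group containing $K$, and two elements $a,b$ of it, with $\langle a^m,b^n\rangle\cap K=S$ for all nonzero $m$ and $n$. Thus a two-generator subgroup can contain any cubulated group, or have unsolvable membership problem, however large the powers to which its generators are raised. We also construct a three-generator subgroup of a right-angled Artin group with unsolvable membership and conjugacy problems.
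\end{abstract}

\title[Non-recursive distortion with two or three generators]{Two-generator subgroups of cubulated groups and three-generator subgroups of right-angled Artin groups can be non-recursively distorted}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\begin{defn}
A group is \emph{cubulated} if it acts geometrically, that is, properly and cocompactly by cubical automorphisms, on a CAT(0) cube complex.
\end{defn}

The basic examples are the right-angled Artin groups (RAAGs), which include the direct products of free groups. Their finitely generated subgroups can be as complicated as arbitrary finitely presented groups: Mihailova \cite{Mih58} found one in $F_2\times F_2$ with unsolvable membership problem. With two generators there is no such complexity.

\begin{thm}[Baudisch \cite{Bau81}, Carr \cite{Car14}]\label{carr}
A subgroup of a RAAG that is generated by two elements is free or free abelian, and is quasi-isometrically embedded.
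\end{thm}

This paper asks what survives of Theorem \ref{carr} if the RAAG is replaced by a cubulated group, or two generators by three.

In the first direction one must allow the generators to be replaced by powers. With this allowance the theorem holds in hyperbolic groups, and in every group that virtually embeds in a RAAG. Wise asked whether two elements of a CAT(0) or automatic group always have powers that generate a free or abelian group \cite[Q 2.7]{Bes04}. Leary and Minasyan \cite[Example 9.4]{LM21} gave a CAT(0) counterexample, which is not cubulated. For lattices in products of trees, Rattaggi \cite{Rat05} and Bondarenko and Bondarenko \cite{BB24} found relations between particular powers. Hagen, Martin and Sartori \cite{HMS25} prove many positive results and record the case of products of two trees as open.

One might expect a weaker statement to hold, for instance that suitable powers generate a subgroup that is undistorted, or residually finite, or of bounded dimension. We measure the first of these properties as follows.

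\begin{defn}
Let $H\le G$ be finitely generated groups with word lengths $|\cdot|_H$ and $|\cdot|_G$. The \emph{distortion} of $H$ is the function $t\mapsto\max\{|h|_H : h\in H,\ |h|_G\le t\}$.
\end{defn}

Our main theorem says that anything that occurs in a finitely generated subgroup of a cubulated group can be made to persist under all powers of two elements.

\begin{thm}\label{main}
Let $K$ be a cubulated group and $S\le K$ a finitely generated subgroup. There are a cubulated group $G$ containing $K$ and elements $a,b\in G$ such that
\[
\langle a^m,b^n\rangle\cap K=S\qquad\text{for all nonzero integers } m,n.
\]
\end{thm}

For $m=n=1$ this is an exercise in small cancellation theory. The content of the theorem is that one pair $a,b$ works for all exponents. It has a metric and an algebraic consequence.

\begin{corollary}\label{metric}
There are elements $a,b$ of a cubulated group such that, for all nonzero $m,n$, the membership problem for $\langle a^m,b^n\rangle$ is unsolvable and its distortion has no recursive upper bound.
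\end{corollary}

\begin{corollary}\label{algebraic}
For every nontrivial cubulated group $K$ there are elements $a,b$ of a cubulated group such that, for all nonzero $m,n$, the group $\langle a^m,b^n\rangle$ contains $K$ and is not residually finite.
\end{corollary}

In particular none of these subgroups is free or abelian, and none virtually embeds in a RAAG.

In the second direction, a three-generator subgroup of a RAAG can have arbitrarily large cohomological dimension \cite{Min14}, and can be free and distorted \cite{Tra16}. The known constructions of subgroups with unsolvable membership problem, from \cite{Mih58} to the free subgroups of Kazachkov \cite{Kaz26}, use many generators. Mihailova's needs a generator for each relator of a group with unsolvable word problem. With three generators it only encodes one-relator groups, whose word problem is solvable. We show that three generators are nevertheless enough.

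\begin{thm}\label{three}
Some direct product of finitely many copies of $F_2$ has a three-generator subgroup $H$ with unsolvable membership problem. The distortion of $H$ has no recursive upper bound, and the conjugacy problem in $H$ is unsolvable.
\end{thm}

By Theorem \ref{carr}, three is the least possible number of generators for each of these conclusions.

The proof of Theorem \ref{main} begins with a lattice in a product of two trees that has a metabelian quotient. Lattices of this kind come from bireversible automata that generate lamplighter groups \cite{BDR16,SS18}, and Caprace and Vast \cite{CV26} describe them as lifts of affine arithmetic groups. In Section \ref{construction} we modify the lift by inserting cube complexes at the branch points of one tree. In Section \ref{twogen} we show that any powers of $a$ and $b$ generate a fixed group of elements supported in one inserted complex. Section \ref{threegen} proves Theorem \ref{three} and is independent of the rest. It encodes a word problem in the action of a fundamental group on an iterated Whitehead product, although the proof uses no homotopy theory beyond asphericity.

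\section{Background}

\begin{notation}
We write $[g,h]=ghg^{-1}h^{-1}$, and $\gamma_i(P)$ for the lower central series of a group $P$, so that $\gamma_3(P)=[[P,P],P]$. The field with three elements is $\F$.
\end{notation}

\subsection{Geometric actions}

Cubulated groups have solvable word problem, as do all CAT(0) groups \cite[III.$\Gamma$.1]{BH99}. In a group with solvable word problem, a recursive bound on the distortion of a subgroup solves its membership problem, since only finitely many words in the generators of the subgroup need to be tested.

We will recognize geometric actions on products by the following lemma.

\begin{lem}\label{product}
Let $G$ act on a locally finite tree $T$ with finitely many orbits of vertices, and on a locally finite CAT(0) cube complex $Y$. If the stabilizer $G_o$ of a vertex $o\in T$ acts geometrically on $Y$, then $G$ acts geometrically on $T\times Y$.
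\end{lem}

\begin{proof}
The elements that move $o$ at most a given distance form finitely many cosets of $G_o$. Each coset has only finitely many elements that move a point of $Y$ at most that distance. So the action is proper. Let $B$ be a ball about $o$ with $GB=T$, and $C\subset Y$ a compact set with $G_oC=Y$. Since $G_o$ preserves $B$, the translates of $B\times C$ cover $T\times Y$.
\end{proof}

\subsection{Small cancellation over free products}

We use the condition $C'(1/6)$ over a free product as in \cite[V.9]{LS77}. Length is measured in syllables.

\begin{thm}\label{sc}
Let $P$ be the quotient of a free product of finitely many groups by finitely many relators that satisfy $C'(1/6)$.
\begin{enumerate}
\item \cite[Corollary V.9.4]{LS77} Each factor embeds in $P$.
\item \cite[Theorem 1]{MS17} If each factor is cubulated, then so is $P$.
\end{enumerate}
\end{thm}

\subsection{A lattice in a product of two trees}

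Consider the group
\[
\Gamma=\langle\, h_i,\ v_j\ \ (i,j\in\F)\ \mid\ h_iv_j=v_{i+j}h_{i-j}\,\rangle ,
\]
and its subgroup $V=\langle v_0,v_1,v_2\rangle$. Any two of $i$, $j$, $i+j$, $i-j$ determine the other two. So the link of the vertex in the presentation complex is complete bipartite, and the universal cover is a product of two $6$-regular trees \cite{Wis07}. We need two standard consequences.

\begin{enumerate}
\item $\Gamma$ acts on one of the factors, $T$, transitively on vertices, and $V$ is the stabilizer of a vertex $o$.
\item For $v\in V$, $i\in\F$ and $\epsilon=\pm1$ there are $i'\in\F$ and $v'\in V$ with $vh_i^\epsilon=h_{i'}^\epsilon v'$.
\end{enumerate}

Let $y$ be an indeterminate and put $x=(1+y)/(1-y)\in\F(y)$. Then $(1-x)(1-y)=y$. Define affine maps of $\F(y)$ by
\[
\rho(h_i)\colon \zeta\mapsto x\zeta+i(1-x),\qquad \rho(v_j)\colon \zeta\mapsto y(\zeta+j).
\]
Both $\rho(h_i)\rho(v_j)$ and $\rho(v_{i+j})\rho(h_{i-j})$ send $\zeta$ to $xy\zeta+jxy+i(1-x)$, so $\rho$ is a homomorphism on $\Gamma$. The image of $V$ is the lamplighter group
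\[
\overline V=\{\zeta\mapsto y^j\zeta+f\ :\ j\in\Z,\ f\in\F[y^{\pm1}]\}.
\]

\begin{lem}\label{kernel}
The group $V\cap\ker\rho$ is normal in $\Gamma$ and acts trivially on $T$.
\end{lem}

\begin{proof}
Let $v\in V\cap\ker\rho$ and write $vh_i^\epsilon=h_{i'}^\epsilon v'$. Then $\rho(h_{i'}^{-\epsilon}h_i^\epsilon)=\rho(v')\in\overline V$. The left side is translation by $(i-i')y/(1+y)$ if $\epsilon=1$, and by $(i'-i)y/(1-y)$ if $\epsilon=-1$. Neither is a Laurent polynomial unless $i=i'$. Hence $i=i'$ and $\rho(v')=1$. So $V\cap\ker\rho$ is normalized by each $h_i$, as well as by $V$. A normal subgroup that fixes $o$ fixes every vertex.
\end{proof}

Let $\Theta$ be the subgroup of $\Gamma/(V\cap\ker\rho)$ consisting of the elements with even exponent sum in the $h_i$. It acts on $T$ with finitely many orbits of vertices. The map $\rho$ is defined on $\Theta$, and
\begin{equation}\label{stab}
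\rho\text{ maps the stabilizer }\Theta_o\text{ isomorphically onto }\overline V.
\end{equation}

\section{The ambient group}\label{construction}

Fix $K$ and $S$ as in Theorem \ref{main}.

\subsection{Two elements of order three}

We first hide $S$ in a group generated by two elements of order three. The method is the usual one for small cancellation embeddings.

\begin{prop}\label{gadget}
There are a cubulated group $\wh P$ containing $K$, elements $p,q\in\wh P$ of order three, and a homomorphism $\eta\colon\wh P\to\F^2$ such that
\begin{enumerate}
\item $\eta(p)=(1,0)$, $\eta(q)=(0,1)$ and $\eta(K)=0$;
\item the subgroup $P=\langle p,q\rangle$ satisfies $P\cap K=S$ and $S\le\gamma_3(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\langle p\rangle$ and $\langle q\rangle$ be cyclic of order three. A group of class two generated by two elements of order three has exponent three. So $\mathbf u=(pq)^3$ and $\mathbf v=(pq^{-1})^3$ lie in $\gamma_3(\langle p\rangle*\langle q\rangle)$. Let $s_1,\dots,s_\ell$ be nontrivial generators of $S$, put $R=1000$, and consider the relators
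\[
\mathbf r_i=s_i^{-1}\,\mathbf u\mathbf v^{iR+1}\,\mathbf u\mathbf v^{iR+2}\cdots\mathbf u\mathbf v^{iR+R}\qquad(1\le i\le\ell).
\]
For $j\geq 1$ the block $\mathbf u\mathbf v^j\mathbf u$ occurs at most once among the cyclic words $\mathbf r_i^{\pm1}$. Indeed the inverses contain $p^{-1}$ in place of $p$, and the exponents of $\mathbf v$ are distinct. So no piece has such a block in its interior, and a piece of $\mathbf r_i$ has fewer than $40iR$ syllables. As $\mathbf r_i$ has more than $6iR^2$ syllables, $C'(1/6)$ holds over both $K*\langle p\rangle*\langle q\rangle$ and $S*\langle p\rangle*\langle q\rangle$.

Let $\wh P$ and $P$ be the respective quotients. By Theorem \ref{sc} the factors embed and $\wh P$ is cubulated. The presentations show that $\wh P=K*_SP$, so $P$ embeds in $\wh P$ and $P\cap K=S$. The relators show that $P=\langle p,q\rangle$, that $S\le\gamma_3(P)$, and that $\eta$ is well defined.
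\end{proof}

\subsection{An affine group and its lift}

Let $D$ be the ring $\F((y))\times\F((y^{-1}))$, which contains $\F(y)$ diagonally. For $d=(d_0,d_\infty)\in D$, let $\ord d$ be the lowest exponent of $y$ in $d_0$ and let $\deg d$ be the highest exponent of $y$ in $d_\infty$. The zero series has order $+\infty$ and degree $-\infty$. Put
\[
D(r,s)=\{d\in D:\ \ord d\ge r,\ \deg d\le s\}.
\]
The set $1+D(1,-1)$ is a multiplicative group. It contains $x^2=1+y/(1-y)^2$.

Let $L$ be the group of maps $\zeta\mapsto y^j\lambda\zeta+d$ of $D$, where $j\in\Z$, $\lambda\in1+D(1,-1)$ and $d\in D$. We call $y^j\lambda$ the \emph{multiplier}. The multipliers in $\rho(\Theta)$ have the form $x^{2i}y^j$, so $\rho(\Theta)\le L$. We write $t_d$ for translation by $d$ and $\mu$ for multiplication by $y$.

Let $L(r,s)$ be the subgroup of $L$ where $j=0$ and $d\in D(r,s)$, and put
\[
E=L(0,0),\qquad U_r=L(r,r-1)=\mu^rU_0\mu^{-r}.
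\]
Reading off the constant terms of $d_0$ and $d_\infty$ gives a homomorphism $\varepsilon\colon E\to\F^2$. It sends $U_0$ onto $\F\times0$ and $U_1$ onto $0\times\F$, and its kernel is $U_0\cap U_1=L(1,-1)$. Form the fiber product
\[
\wh E=\{(e,g)\in E\times\wh P:\ \varepsilon(e)=\eta(g)\}.
\]
We embed $U_0$ and $U_1$ in $\wh E$ by
\[
\sigma_0(e)=(e,p^i)\ \text{ if }\varepsilon(e)=(i,0),\qquad \sigma_1(e)=(e,q^j)\ \text{ if }\varepsilon(e)=(0,j).
\]

\begin{defn}
The group $\wt L$ is the HNN extension of $\wh E$ with stable letter $\wt\mu$ and relations
\[
\wt\mu\,\sigma_0(e)\,\wt\mu^{-1}=\sigma_1(\mu e\mu^{-1})\qquad(e\in U_0).
\]
The homomorphism $\pi\colon\wt L\to L$ is given by $\pi(e,g)=e$ and $\pi(\wt\mu)=\mu$.
\end{defn}

The map $\pi$ is onto, since $\mu$ and $E$ generate $L$. We identify $\ker\eta$ with the subgroup $1\times\ker\eta$ of $\wh E$. In this way $K$ and $\gamma_3(P)$ become subgroups of $\ker\pi$.

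For $e\in U_r$ put $\sigma_r(e)=\wt\mu^r\sigma_0(\mu^{-r}e\mu^r)\wt\mu^{-r}$. This agrees with the earlier definition when $r=1$. The maps $\sigma_0$ and $\sigma_1$ agree on $U_0\cap U_1$, so $\sigma_r$ and $\sigma_{r+1}$ agree on $U_r\cap U_{r+1}$. Moreover the set of $r$ for which $U_r$ contains a given element is an interval. Hence each $e\in\bigcup_rU_r$ has a well defined \emph{lift} $\wt e=\sigma_r(e)$. Lifting is a homomorphism on each $U_r$, and it turns conjugation by $\mu$ into conjugation by $\wt\mu$.

The next lemma is a form of the familiar fact that each element of a discrete normal subgroup of a topological group has open centralizer.

\begin{lem}\label{small}
For each $g\in\ker\pi$ there is an $r\geq1$ such that $g$ commutes with $\wt t_d$ for all $d\in D(r,-r)$.
\end{lem}

\begin{proof}
We prove more. If $g\in\wt L$ and $\pi(g)$ has multiplier $\kappa$, then for some $r$ we have $g\,\wt t_d\,g^{-1}=\wt t_{\kappa d}$ for all $d\in D(r,-r)$. This holds for $g=\wt\mu^{\pm1}$. It holds for $g\in\wh E$ because $\wt t_d=(t_d,1)$ when $d\in D(1,-1)$. It passes to products, because multiplication by $\kappa$ sends $D(r',-r')$ into $D(r,-r)$ once $r'$ is large.
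\end{proof}

\subsection{The cube complex}

Let $\wh P$ act geometrically on the CAT(0) cube complex $X$. After subdividing, we may assume that $p$ fixes a vertex $x_0$ and $q$ fixes a vertex $x_1$. The group $\wh E$ acts on $X$ through its second coordinate, and $\sigma_i(U_i)$ fixes $x_i$ for $i=0,1$.

Start with the space $\wt L\times_{\wh E}X$, which has one copy of $X$ for each coset of $\wh E$. For each coset $g\sigma_0(U_0)$, attach a new edge from $[g,x_0]$ to $[g\wt\mu^{-1},x_1]$. The relations of $\wt L$ make this independent of the representative $g$. Call the result $Y$. Collapsing each copy of $X$ to a point gives the Bass--Serre tree of $\wt L$. So $Y$ is a CAT(0) cube complex, and $\wt L$ acts on it.

\begin{lem}\label{vertical}
The complex $Y$ is locally finite, and $\wt V=\pi^{-1}(\overline V)$ acts geometrically on it.
\end{lem}

\begin{proof}
We have $D=\F[y^{\pm1}]\oplus D(0,-1)$. Indeed, the negative part of $d_0$ and the nonnegative part of $d_\infty$ add up to the unique Laurent polynomial $f$ with $d-f\in D(0,-1)$. It follows that $L=\overline VU_0$ and $\overline V\cap U_0=1$. Therefore $\wt V$ acts simply transitively on the new edges, and transitively on the copies of $X$.

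The stabilizer of the base copy is $\wt V\cap\wh E$. Since $\overline V\cap E=\{t_i:i\in\F\}$, this stabilizer projects isomorphically onto $\eta^{-1}\{(i,i):i\in\F\}$, which has index three in $\wh P$. So it acts geometrically on $X$. Thus $\wt V$ has finitely many orbits of cells in $Y$, with finite stabilizers, and both claims follow.
\end{proof}

\begin{defn}
We put $G=\{(\theta,g)\in\Theta\times\wt L:\ \rho(\theta)=\pi(g)\}$, and identify $\ker\pi$ with the subgroup $1\times\ker\pi$ of $G$. In particular $K\le G$.
\end{defn}

\begin{prop}\label{cubulated}
The group $G$ acts geometrically on $T\times Y$.
\end{prop}

\begin{proof}
Since $\pi$ is onto, $G$ surjects onto $\Theta$ and has finitely many orbits of vertices in $T$. By \eqref{stab}, the second coordinate maps $G_o$ isomorphically onto $\wt V$. Apply Lemmas \ref{vertical} and \ref{product}.
\end{proof}

\section{Two-generator subgroups}\label{twogen}

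The map $\rho(h_1^2)$ is $\zeta\mapsto x^2\zeta+(1-x^2)$. It lies in $L(1,-1)$, so it has a lift. We define
\[
a=\bigl(h_1^2,\ \wt{\rho(h_1^2)}\bigr),\qquad b=(v_0,\ \wt\mu).
\]
Note that $b$ fixes the vertex $o\in T$.

\begin{notation}
Fix $m,n\ge1$ and let $\Delta=\langle a^m,b^n\rangle$. Let $\Delta'\le\wt L$ be the projection of $\Delta$, and let $\Delta'_o\le\Delta'$ be the projection of the stabilizer of $o$ in $\Delta$. Put $M=\Delta\cap\ker\pi$, viewed as a subgroup of $\wt L$, and let $W$ be the normalizer of $M$ in $\wt L$.
\end{notation}

We have $\wt\mu^n\in\Delta'_o$ and $\Delta'\le W$. By \eqref{stab}, an element of $G$ that fixes $o$ and maps tr\-iv\-ially to $L$ has trivial first coordinate. Hence
\begin{equation}\label{source}
\Delta'_o\cap\ker\pi=M.
\end{equation}
Our goal is to show that $M$ contains $\gamma_3(P)$, and \eqref{source} will be our source of elements of $M$.

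\subsection{Splitting a translation}

For $d=(d_0,d_\infty)\in D$, let $\alpha(d)$ be the lift of translation by $(d_0,0)$, and let $\beta(d)$ be the lift of translation by $(0,d_\infty)$. These lifts always exist. Since lifting is a homomorphism on each $U_r$, we have the following rules.

\begin{enumerate}
\item[(a)] $\alpha$ and $\beta$ are homomorphisms from the additive group of $D$ to $\wt L$.
\item[(b)] Conjugation by $\wt\mu$ sends $\alpha(d)$ to $\alpha(yd)$ and $\beta(d)$ to $\beta(yd)$.
\item[(c)] If $\ord d>\deg d'$, then $\alpha(d)$ commutes with $\beta(d')$. If $\ord d>\deg d$, then $\wt t_d=\alpha(d)\beta(d)$.
\end{enumerate}

In the borderline case $\ord d=\deg d'=0$, both lifts lie in $\wh E$. There $\alpha(d)$ has second coordinate $p^{\pm1}$ and $\beta(d')$ has second coordinate $q^{\pm1}$, while their first coordinates commute. This gives one more rule.

\begin{enumerate}
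\item[(d)] If $\ord d=\deg d'=0$, then $\gamma_3\langle\alpha(d),\beta(d')\rangle=\gamma_3(P)$.
\end{enumerate}

We do not know that $\Delta'$ contains any nontrivial value of $\alpha$ or $\beta$. The Frobenius map shows that it approximates some of them, and that is enough.

\begin{lem}\label{split}
There is a nonzero $z\in\F(y)\cap D(1,-1)$ such that $n$ divides $\ord z$ and $\deg z$, such that $\wt t_z\in\Delta'$, and such that $\alpha(z),\beta(z)\in W$.
\end{lem}

\begin{proof}
Put $\delta=1-x^{2m}$, a nonzero element of $D(1,-1)$, and let
\[
Z=\{d\in\F(y)\cap D(1,-1):\ \wt t_d\in\Delta'\}.
\]
This is an additive group. Conjugation by $a^m$ shows that it is closed under multiplication by $x^{2m}$, and hence by $\delta$.

Let $\nu>n$ be a power of $3$, so that $1-x^{2m\nu}=\delta^\nu\in D(\nu,-\nu)$. The second coordinates of $a^{m\nu}$ and $b^na^{m\nu}b^{-n}$ are the lifts of
\[
\zeta\mapsto x^{2m\nu}\zeta+\delta^\nu\qquad\text{and}\qquad\zeta\mapsto x^{2m\nu}\zeta+y^n\delta^\nu .
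\]
Both maps lie in $L(1,-1)$. Taking their quotient, we find $(y^n-1)\delta^\nu\in Z$. Thus
\[
z=(y^n-1)\delta^{n\nu}
\]
belongs to $Z$. Its order $n\nu\ord\delta$ and its degree $n+n\nu\deg\delta$ are multiples of $n$.

Now put $\omega=y^{-2n\ord\delta}\delta^{2n}$. Its expansion in $\F((y))$ lies in $1+y\F[[y]]$, and its degree is negative. In other words $\omega-(1,0)\in D(1,-1)$. Raising to the power $3^j$ and multiplying by $z=(z_0,z_\infty)$ gives
\[
z\omega^{3^j}=(z_0,0)+d_j\qquad\text{with }d_j\in D(3^j,-3^j).
\]
The element $z\delta^{2n3^j}$ lies in $Z$, and $z\omega^{3^j}$ is obtained from it by multiplying by a power of $y^n$. Since $\wt\mu^n\in\Delta'$, the lift of translation by $z\omega^{3^j}$ lies in $\Delta'$. That lift is $\alpha(z)\,\wt t_{d_j}$.

Let $g\in M$. By Lemma \ref{small}, $g$ commutes with $\wt t_{d_j}$ for large $j$. So $\alpha(z)g\alpha(z)^{-1}$ is a conjugate of $g$ by an element of $\Delta'$, and lies in $M$. As $\alpha(z)$ has order three, $\alpha(z)\in W$. Finally $\beta(z)=\alpha(z)^{-1}\wt t_z\in W$.
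\end{proof}

Next we use the local finiteness of $T$ to move into the stabilizer of $o$.

\begin{lem}\label{fix}
There is a nonzero $c\in\F(y)$ such that $n$ divides $\ord c$ and $\deg c$, such that $\alpha(c),\beta(c)\in W$, and such that $\alpha(c)\beta(c)$ and $\alpha(c)^{-1}\beta(c)^{-1}$ both lie in $\Delta'_o$.
\end{lem}

\begin{proof}
Take $z$ from Lemma \ref{split}, and $g\in\Delta$ with second coordinate $\wt t_z=\alpha(z)\beta(z)$. Since $b$ fixes $o$ and $T$ is locally finite, there is a positive multiple $N$ of $n$ such that $b^N$ fixes $go$ and $g^{-1}o$. Then both commutators $[g^{\pm1},b^N]$ fix $o$. Their second coordinates are
\[
\alpha(\pm z)\,\beta(\pm z)\,\alpha(\mp y^Nz)\,\beta(\mp y^Nz).
\]
The middle two factors commute by (c). So the product is $\alpha(\pm c)\beta(\pm c)$, where $c=(1-y^N)z$. We have $\ord c=\ord z$ and $\deg c=N+\deg z$. Also $\alpha(c)=[\alpha(z),\wt\mu^N]$ and $\beta(c)=[\beta(z),\wt\mu^N]$ lie in $W$.
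\end{proof}

\subsection{Elements common to all powers}

The element $c$ depends on $m$ and $n$, and has a long expansion. We now shift two copies of it until rule (d) applies. This removes all dependence on the exponents.

\begin{prop}\label{core}
The group $M$ contains $\gamma_3(P)$.
\end{prop}

\begin{proof}
Take $c$ from Lemma \ref{fix} and put
\[
c_1=y^{-\ord c}c,\qquad c_2=y^{-\deg c}c,\qquad \alpha_i=\alpha(c_i),\qquad\beta_i=\beta(c_i).
\]
The pair $\alpha_i,\beta_i$ is conjugate to the pair $\alpha(c),\beta(c)$ by a power of $\wt\mu^n\in\Delta'_o$. Hence $\alpha_i$ and $\beta_i$ lie in $W$, while $\alpha_i\beta_i$ and $\alpha_i^{-1}\beta_i^{-1}$ lie in $\Delta'_o$. It follows that
\[
[\alpha_1,\beta_1],\qquad[\alpha_2,\beta_2],\qquad[\alpha_1\beta_1,\alpha_2\beta_2]
\]
all lie in $\Delta'_o$. They lie in $\ker\pi$ too, because translations of $D$ commute. By \eqref{source} they lie in $M$.

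We now work in $W/M$, with the subgroups $A=\langle\alpha_1,\beta_2\rangle$ and $B=\langle\alpha_2,\beta_1\rangle$. By (a) and the first two relations, every element of $A$ commutes with every element of $B$. The third relation therefore reads
\[
1=[\alpha_1\beta_1,\ \beta_2\alpha_2]=[\alpha_1,\beta_2]\,[\beta_1,\alpha_2].
\]
So $[\alpha_1,\beta_2]$ belongs to $B$, and is central in $A$. Thus $A$ is nilpotent of class at most two.

Back in $\wt L$, this says that $\gamma_3\langle\alpha_1,\beta_2\rangle\le M$. Since $\ord c_1=\deg c_2=0$, rule (d) identifies this subgroup with $\gamma_3(P)$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ contains $K$ and is cubulated by Proposition \ref{cubulated}. We may assume that $m$ and $n$ are positive. Propositions \ref{gadget} and \ref{core} give $S\le\gamma_3(P)\le\Delta$.

For the other inclusion, let $\wh E_P$ be the subgroup of $\wh E$ whose second coordinate lies in $P$. It contains both $\sigma_0(U_0)$ and $\sigma_1(U_1)$, so Britton's lemma gives $\langle\wh E_P,\wt\mu\rangle\cap\wh E=\wh E_P$. The second coordinates of $a$ and $b$ lie in $\langle\wh E_P,\wt\mu\rangle$. Hence $\Delta\cap K\le P\cap K=S$.
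\end{proof}

\begin{proof}[Proof of Corollary \ref{metric}]
Take $K=F_2\times F_2$, and let $S$ be a finitely generated subgroup with unsolvable membership problem \cite{Mih58}. An element of $K$ lies in $S$ if and only if it lies in $\langle a^m,b^n\rangle$. So the latter subgroup has unsolvable membership problem in $G$, and its distortion has no recursive bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algebraic}]
Take $S=K$. A quotient of $\langle a^m,b^n\rangle$ of finite order $N$ kills $\langle a^{mN},b^{nN}\rangle$, which contains $K$.
\end{proof}

\section{Three-generator subgroups of RAAGs}\label{threegen}

\subsection{The subgroup}

Collins and Miller \cite{CM99} constructed a group $Q_0$ with unsolvable word problem and a finite aspherical presentation. Call its generators $x_1,\dots,x_d$. We apply the embedding of Higman, Neumann and Neumann \cite[Theorem IV.3.1]{LS77}, adding generators $u,u',v$ and the relations
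\[
vuv^{-1}=u',\qquad v\,(u'^{-i}uu'^{i})\,v^{-1}=x_i\,u^{-i}u'u^{i}\quad(1\le i\le d).
\]
The result is an HNN extension of $Q_0*\langle u,u'\rangle$ along free subgroups with the displayed bases, so the new presentation is aspherical. Using these relations to eliminate $u'$ and the $x_i$ does not change the homotopy type of the presentation complex. We obtain an aspherical presentation
\[
Q=\langle u,v\mid r_1,\dots,r_k\rangle=F/R
\]
of a group with unsolvable word problem, where $F$ is free on $u,v$. By asphericity, $Q$ is torsion-free and $R/[R,R]$ is a free $\Z Q$-module on $r_1,\dots,r_k$.

Put $r_0=r_{k+1}=1$, and define
\[
c_i=r_i^{-1}r_{i+1}\quad(0\le i\le k),\qquad c_\infty=1.
\]
The elements $c_0,\dots,c_k$ normally generate $R$, and their product is trivial. Let $F_3=F*\langle w\rangle$, and let $\phi_i\colon F_3\to F$ be the retraction that sends $w$ to $c_i$.

\begin{defn}
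The group $H$ is the image of $(\phi_0,\dots,\phi_k,\phi_\infty)\colon F_3\to F^{k+2}$. We write $H_i$ for its intersection with the factor of index $i$. This is a normal subgroup of $F$.
\end{defn}

We will find an element $\xi\in F$ whose centralizer modulo $H_\infty$ is exactly $R$.

\subsection{An iterated commutator}

Choose $f_1,\dots,f_k\in F$ with distinct images in $Q$. For $1\le j\le k$, define words in variables $z_1,\dots,z_j$, with coefficients in $F$, by $\xi_1(z_1)=f_1z_1f_1^{-1}$ and
\[
\xi_j(z_1,\dots,z_j)=\prod_{i=1}^{j}\bigl[\,\xi_{j-1}(z_1,\dots,\wh{z_i},\dots,z_j),\ f_jz_if_j^{-1}\,\bigr]^{(-1)^i}.
\]
The factors are taken in increasing order of $i$, and the hat marks an omitted variable. We put $\xi=\xi_k(r_1,\dots,r_k)\in R$.

This recursion is the Samelson product in a simplicial group \cite{Cur71}. The connection between intersections of normal subgroups and homotopy groups, which suggests it, is developed by Wu \cite{Wu01} and by Ellis and Mikhailov \cite{EM10}. We check directly what we need.

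\begin{lem}\label{cycle}
The word $\xi_j$ becomes trivial under each of the substitutions $z_1=1$, $z_j=1$ and $z_i=z_{i+1}$.
\end{lem}

\begin{proof}
The case $j=1$ is clear, and we use induction. If $z_1=1$, then the first commutator has trivial second entry, and the others have trivial first entry. The case $z_j=1$ is symmetric. If $z_i=z_{i+1}$, then the factors numbered $i$ and $i+1$ are adjacent and mutually inverse, and the others have trivial first entry.
\end{proof}

\begin{lem}\label{yes}
If $g\in R$, then $[\xi,g]\in H_\infty$.
\end{lem}

\begin{proof}
For $0\le j\le k$ put $d_j=c_jw^{-1}$, so that $\phi_j(d_j)=1$ and $\phi_\infty(d_j)=c_j$. Fix $i$ with $0\le i\le k$, and define elements of $F_3$ by
\[
z_l=d_0\cdots d_{l-1}\quad(0\le l\le i),\qquad z_l=(d_l\cdots d_k)^{-1}\quad(i<l\le k+1).
\]
Then $z_0=z_{k+1}=1$ and $\phi_\infty(z_l)=r_l$. Also $z_j^{-1}z_{j+1}=d_j$ whenever $j\ne i$. So the element $\chi=\xi_k(z_1,\dots,z_k)$ has $\phi_\infty(\chi)=\xi$, and Lemma \ref{cycle} gives $\phi_j(\chi)=1$ for all $j\ne i$ with $0\le j\le k$.

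For $f\in F$, the commutator $[\chi,fd_if^{-1}]$ is therefore killed by all of $\phi_0,\dots,\phi_k$. Its image $[\xi,fc_if^{-1}]$ under $\phi_\infty$ lies in $H_\infty$. So modulo $H_\infty$, the element $\xi$ commutes with every conjugate of every $c_i$. These conjugates generate $R$.
\end{proof}

\begin{lem}\label{no}
If $g\in F\setminus R$, then $[\xi,g]\notin H_\infty$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the exterior algebra of $\Z^k$, with basis $e_1,\dots,e_k$ in degree one, and put $e_0=e_{k+1}=0$. Let $\mathcal U$ be the group of upper unitriangular matrices of size $k+1$ whose $(j,j')$ entry lies in $\Lambda^{j'-j}$. It is nilpotent of class at most $k$. We write $E_{j,j'}$ for the matrix units.

Extend $f_1,\dots,f_k$ to a transversal $\mathcal T$ of $R$ in $F$. The elements $fr_if^{-1}$, with $f\in\mathcal T$ and $1\le i\le k$, give a $\Z$-basis of $R/[R,R]$. As $R$ is free, they form a basis of the free nilpotent group $R/\gamma_{k+1}(R)$. So there is a homomorphism $\Psi\colon R\to\mathcal U$ with
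\[
\Psi(f_jr_if_j^{-1})=1+e_iE_{j,j+1},\qquad\Psi(fr_if^{-1})=1\quad\text{for }f\in\mathcal T\setminus\{f_1,\dots,f_k\}.
\]
For $h\in R$, let $I(h)\in\Lambda^k\cong\Z$ be the upper right entry of $\Psi(h)$. We will show that $I$ is nonzero on $[\xi,g]$ and zero on $H_\infty$.

\emph{The value on $[\xi,g]$.} We have $[1+AE_{1,j},1+BE_{j,j+1}]=1+ABE_{1,j+1}$ for $j\geq2$. By induction,
\[
\Psi\bigl(\xi_j(r_{i_1},\dots,r_{i_j})\bigr)=1+\kappa_j\,(e_{i_1}\wedge\dots\wedge e_{i_j})\,E_{1,j+1},
\]
where $\kappa_1=1$ and $\kappa_j=\kappa_{j-1}\sum_{i=1}^j(-1)^i(-1)^{j-i}=(-1)^jj\,\kappa_{j-1}$. Thus $I(\xi)=\pm k!$.

The image of $g$ in $Q$ has infinite order, so it does not permute the images of $f_1,\dots,f_k$. Choose $j$ such that $gf_j$ lies in none of the cosets $Rf_l$. Then $\Psi$ kills $(gf_j)r_i(gf_j)^{-1}$ for every $i$. The element $g\xi g^{-1}$ is built by the same recursion as $\xi$, with each $f_l$ replaced by $gf_l$. Every word at stage $j$ of this recursion is killed by $\Psi$, and so is every later one. Hence $\Psi([\xi,g])=\Psi(\xi)$, and $I([\xi,g])\ne0$.

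\emph{The value on $H_\infty$.} Suppose that $\omega\in F_3$ is killed by $\phi_0,\dots,\phi_k$. Then $\omega$ lies in the kernel of the map $F_3\to Q$ that kills $w$. This kernel is generated by $R$ and the elements $fwf^{-1}$ with $f\in\mathcal T$. Fix an expression for $\omega$ in these generators. Given $e\in\Lambda^1$, replace each factor $h\in R$ by $\Psi(h)$, each factor $(f_jwf_j^{-1})^{\pm1}$ by $1\pm eE_{j,j+1}$, and every other factor by $1$. Let $J(e)$ be the upper right entry of the resulting product. Then
\[
J(0)=I(\phi_\infty(\omega)),\qquad J(e_{i+1}-e_i)=I(\phi_i(\omega))=0\quad(0\le i\le k).
\]
Any monomial that contains $e$ twice vanishes in $\Lambda$, so $J$ is an affine function of $e$. The $k+1$ vectors $e_{i+1}-e_i$ sum to zero. Therefore
\[
(k+1)J(0)=\sum_{i=0}^kJ(e_{i+1}-e_i)=0,
\]
and $I(\phi_\infty(\omega))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
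For $g\in F$ let $\tau_g=(1,\dots,1,[\xi,g])\in F^{k+2}$. By Lemmas \ref{yes} and \ref{no}, we have $\tau_g\in H$ if and only if $g$ is trivial in $Q$. So the membership problem for $H$ is unsolvable, and the distortion of $H$ has no recursive bound.

For the conjugacy problem we follow Miller's argument for fiber products \cite{Mil71}. The elements $c_0,\dots,c_k,c_\infty$ are distinct, since their classes in $R/[R,R]$ are. So for each $i$ the normal subgroups $\phi_i(\ker\phi_j)$ of $F$, with $j\ne i$, are nontrivial. Their iterated commutator is nontrivial and lies in $H_i$. Hence $H_i$ contains a nontrivial commutator $\delta_i$, which is not a proper power in $F$ \cite{Sch59}. The centralizer of $\delta=(\delta_0,\dots,\delta_k,\delta_\infty)$ in $F^{k+2}$ is then $\prod_i\langle\delta_i\rangle$, which lies in $H$.

Since $H_\infty$ is normal in $F$, the element $\tau_g\delta\tau_g^{-1}$ belongs to $H$, and we can find a word for it in the generators of $H$ by enumeration. It is conjugate to $\delta$ in $H$ if and only if $\tau_g\in H$, that is, if and only if $g$ is trivial in $Q$.
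\end{proof}

\subsection{Questions}

When $S$ is nontrivial, the conclusion of Theorem \ref{main} forces $G$ not to be residually finite. The conclusion of Corollary \ref{metric} has no such obvious consequence.

\begin{ques}
Do any two elements of a residually finite cubulated group have powers that generate an undistorted subgroup? Is this true in an arithmetic cocompact lattice in a product of two trees?
\end{ques}

The group $H$ of Theorem \ref{three} is far from free, and it needs many direct factors.

\begin{ques}
Can a free subgroup of rank three in a RAAG have unsolvable membership problem? What is the least number of free factors for which Theorem \ref{three} holds?
\end{ques}

\end{document}
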